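\documentclass[11pt]{article}
\usepackage{amsthm}
\usepackage{amsfonts}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\dist}{\operatorname{dist}}

\title{Treewidth fragility from fractional separators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that for every weighting of its vertices, a graph $G$ has a fractional balanced separator whose squared Euclidean norm is at most $D$.
We show that for every $k$, the vertex set of $G$ can be partitioned into $k$ parts so that deleting any one of them leaves a graph of tree-width $O(Dk^{1+\eps})$.
The Euclidean norm cannot be replaced by the $\ell_p$-norm for any $p>2$, the exponent of $k$ cannot be less than $1$, and an analogous statement holds in every dimension.
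We use this to show that the best possible width in Baker's decomposition of $K_t$-minor-free graphs into $k$ parts is $t^{2+o(1)}k$.
\end{abstract}

Color each vertex of a connected planar graph by its distance from a fixed vertex, taken modulo $k$.
Deleting any one color class leaves a graph of tree-width $O(k)$, and this fact is the basis of Baker's approximation schemes~\cite{baker}.
A class of graphs is \emph{tree-width fragile}~\cite{dvorak} if for every $k$ there is $w$ such that each graph $G$ of the class has a partition $A_1,\ldots,A_k$ of its vertex set with $\tw(G-A_i)\le w$ for all $i$.
Eppstein~\cite{eppstein} established this property for apex-minor-free graphs, and DeVos et al.~\cite{devos} derived it for all proper minor-closed classes from the Graph Minor Structure Theorem.
On the other hand, Berger, Dvo\v{r}\'ak and Norin~\cite{bdn} proved that $3$-dimensional grids with diagonals violate it even for $k=2$, although they have bounded degree and small separators.

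These results suggest that a class is tree-width fragile as soon as it is at most $2$-dimensional in a suitable sense. We prove such a theorem, with dimension measured by separators alone.

For $X,Y\subseteq V(G)$, a \emph{fractional $X$--$Y$ separator} is a function $\gamma:V(G)\to[0,1]$ whose values sum to at least $1$ on every path from $X$ to $Y$, including one-vertex paths.
Let $p,D\ge1$ and $0<\alpha\le 1$. We say that $G$ has \emph{$(p,D,\alpha)$-separators} if for every $\mu:V(G)\to[0,\infty)$ there are sets $X,Y$ with $\mu(X),\mu(Y)\ge\alpha\mu(V(G))$ and a fractional $X$--$Y$ separator $\gamma$ with
$$\sum_{v\in V(G)}\gamma(v)^p\le D.$$
A class has \emph{$\ell_p$-separators} if the same $D$ and $\alpha$ work for all its graphs.
The example to keep in mind is the $d$-dimensional grid of side $n$, where the constant function $1/n$ separates two opposite sides and has $\ell_d$-norm $1$.
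Our main result is the following.

\begin{theorem}\label{thm-main}
For every integer $d\ge2$ and all $\alpha,\eps>0$ there exists $c$ with the following property.
If $G$ has $(d,D,\alpha)$-separators and $k\ge1$, then there are sets $A_1,\ldots,A_k\subseteq V(G)$ such that each vertex belongs to at most $d-1$ of them and
$$\tw(G-A_i)\le cDk^{d-1+\eps}\qquad\text{for }1\le i\le k.$$
The same holds with edges in place of vertices.
\end{theorem}

For $d=2$ the sets are disjoint, and for $k=d$ their complements cover $V(G)$. This gives the next statement.

\begin{corollary}\label{cor-fragile}
Every class with $\ell_2$-separators is tree-width fragile. The graphs of every class with $\ell_d$-separators can be partitioned into $d$ induced subgraphs of bounded tree-width.
\end{corollary}

The exponent $d-1$ in Theorem~\ref{thm-main} cannot be lowered. Indeed, the $d$-dimensional grid of side $n$ has tree-width $\Omega(n^{d-1})$, some $A_i$ has at most $(d-1)n^d/k$ vertices, and we can take $n$ to be a small multiple of $k$.

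Our first application concerns minor-closed classes. Let $w(t,k)$ be the least $w$ such that every $K_t$-minor-free graph $G$ has a partition $A_1,\ldots,A_k$ of its vertex set with $\tw(G-A_i)\le w$ for all $i$.
This number appears in the exponent of the running time of algorithms based on such partitions.
Demaine, Hajiaghayi and Kawarabayashi~\cite{dhk} showed that $w(t,k)$ is linear in $k$ for fixed $t$.
The dependence on $t$ is inherited from the structure theorem, for which Gorsky, Seweryn and Wiederrecht~\cite{gsw} obtained bounds of order $t^{2300}$.
We determine $w(t,k)$ up to a factor $t^{o(1)}$, uniformly in $k$.

\begin{theorem}\label{thm-minor}
For every $\eps>0$ there exists $c$ such that $w(t,k)\le ct^{2+\eps}k$ for all $t,k\ge2$.
Conversely, there exists $c'>0$ such that $w(t,k)\ge c't^2k$ for all sufficiently large $t$ and all $k\ge2$.
\end{theorem}

Theorem~\ref{thm-main} yields the bound $O(t^{2+\eps}k^{1+\eps})$, for vertex partitions as well as for edge partitions, without the structure theorem or the grid theorem. In particular, it gives a new proof of both theorems of DeVos et al.
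We use~\cite{gsw} only when $k$ exceeds a fixed power of $t$, to get rid of the factor $k^\eps$.
We do not know whether $\eps$ can be removed from Theorems~\ref{thm-main} and~\ref{thm-minor}.
The bound $w(t,k)=O(t^2k)$ would imply that $K_t$-minor-free graphs have balanced separators of order $O(t\sqrt n)$, a conjecture of Alon, Seymour and Thomas settled only recently (see~\cite{cls}).

Theorem~\ref{thm-main} also applies to classes with arbitrarily large clique minors.
A family of balls has \emph{ply} at most $q$ if no point lies in more than $q$ of them.
For bounded ply and dimension, the intersection graphs of such families have small separators~\cite{mttv} and are fractionally tree-width fragile~\cite{box}. We obtain the following integral statement.

\begin{theorem}\label{thm-balls}
Intersection graphs of disks of bounded ply are tree-width fragile.
For every fixed $d\ge 2$, the intersection graph of balls of ply at most $q$ in $\bb{R}^d$ can be partitioned into $d$ induced subgraphs of tree-width $O(q)$.
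\end{theorem}

The grids of~\cite{bdn} have $\ell_3$-separators, and their balanced separators have order $n^{2/3}$, where $n$ is the number of vertices.
Fragility in fact fails immediately beyond the range of Corollary~\ref{cor-fragile}, even for graphs whose separators are as small as those of planar graphs.

\begin{theorem}\label{thm-sharp}
There is a subgraph-closed class of graphs of bounded maximum degree, with balanced separators of order $O(\sqrt n)$ and with $\ell_p$-separators for every $p>2$, whose graphs cannot be partitioned into two induced subgraphs of bounded tree-width.
\end{theorem}

\bigskip

We now outline the proof of Theorem~\ref{thm-main} for $d=2$.
We approximate $G$ by a sequence of finer and finer $2$-dimensional complexes. Each vertex of $G$ has a size, and the squares of the sizes sum to $O(D)$ over each cell.
A random point of a triangle of the complex is then covered by $O(D)$ vertices. After their removal, we can project radially onto the $1$-skeleton, as in the deformation theorem of Federer and Fleming~\cite{ff}.
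In a $1$-dimensional complex there is room for several disjoint cuts, and we reserve a thin band for each of them.
The next complex is so fine that each of its cells meets at most one band, and the vertices removed in the next step receive the color of the band that contains them. Consequently, a cut never becomes more expensive once it has been reserved.
The assumption on separators is used only to split the cells in which the sizes have become too large.

Reserving room for all $k$ colors in each cell would be too expensive. Instead, we follow the boundary of a cell through $O(\log k)$ refinements, until it has branched into $k$ disjoint barriers, and only then reserve one barrier for each color. In this way each cell serves a bounded number of colors.

The approximations are constructed in Section~\ref{sec-covers}, and Theorem~\ref{thm-main} is proved in Section~\ref{sec-main}.
We prove Theorem~\ref{thm-minor} in Section~\ref{sec-minor}, and Theorems~\ref{thm-balls} and~\ref{thm-sharp} in Section~\ref{sec-geom}.

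\section{Covers of graphs and their refinements}\label{sec-covers}

In this section and the next one, $G=(V,E)$ is a graph with $(d,D,\alpha)$-separators. We can assume that it has no isolated vertices. Let
$$\Delta_0=3^{4d+5},\qquad \Delta=\Delta_0\,20^{\Delta_0},\qquad N=20M,$$
where $M$ is an integer that is sufficiently large in terms of $d$ and $\eps$.
The letter $C$ denotes positive numbers depending only on $d$, and $K$ denotes positive numbers depending only on $d$, $\alpha$ and $M$. Their values may change from one occurrence to the next.
In these two sections, $\|\cdot\|$ is the maximum norm. We will use the $2$-Lipschitz function $b(x)=\max(0,\min(1,2-2|x|))$, which equals $1$ on $[-\frac12,\frac12]$ and vanishes outside $(-1,1)$.

Let $E_v$ be the set of edges incident with a vertex $v$, and for $S\subseteq E$ let $V(S)$ be the set of ends of the edges of $S$.
For a function $f$ from $E$ to a metric space, let $\nabla f(v)$ be the diameter of $f(E_v)$.
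For $\omega:V\to(0,1]$, the \emph{load} of $S\subseteq E$ is
$$\omega[S]=\sum_{v\in V(S)}\omega(v)^d.$$
A \emph{cover} $(\mc{C},\varphi,\omega)$ consists of a finite family $\mc{C}$ of non-empty subsets of $E$, called \emph{cells} (repetitions are allowed), a function $\varphi_Q:E\to[0,1]$ vanishing outside $Q$ for each cell $Q$, and a function $\omega:V\to(0,1]$, such that
$$\max_{Q}\varphi_Q(e)=1\ \text{ for all }e\in E,\qquad \nabla\varphi_Q\le\omega\ \text{ for all }Q\in\mc{C}.$$
We write $\varphi(e)$ for the vector $(\varphi_Q(e))_{Q\in\mc{C}}$. Note that
\begin{equation}\label{eq:small}
\text{if $\omega(v)<1$, $e\in E_v$ and $\varphi_Q(e)=1$, then $E_v\subseteq Q$.}
\end{equation}
The \emph{degree} of the cover is the maximum number of cells meeting one cell, counting the cell itself. Two cells are \emph{close} if some cell meets both of them.

Our first tool reduces the number of non-zero coordinates of $\varphi(e)$.
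Let $q\ge2$ be an integer, and choose a \emph{multiplier} $a_Q\in[1,2]$ for each cell.
Let $x_1(e)\ge x_2(e)\ge\ldots$ be the numbers $a_Q\varphi_Q(e)$ in non-increasing order, followed by zeros; thus $1\le x_1(e)\le2$.
Provided that $x_1>x_q$ everywhere, we define the \emph{gap} $g$ and the \emph{$q$-projection} $\pi$ by
$$g(e)=x_1(e)-x_q(e),\qquad \pi_Q(e)=\frac{\max(0,a_Q\varphi_Q(e)-x_q(e))}{g(e)}.$$
The largest coordinate of $\pi(e)$ is $1$, at most $q-1$ coordinates are non-zero, and $\pi_Q$ vanishes wherever $\varphi_Q$ does.
Both $g$ and the numerator of $\pi_Q$ are $4$-Lipschitz functions of $\varphi(e)$, and so
\begin{equation}\label{eq:lip}
|g(e)-g(e')|\le4\|\varphi(e)-\varphi(e')\|,\qquad \|\pi(e)-\pi(e')\|\le\frac{8\|\varphi(e)-\varphi(e')\|}{g(e')}.
\end{equation}
For a vertex $v$, let $g(v)=\max_{e\in E_v}g(e)$. By (\ref{eq:lip}), we have $\nabla\pi(v)\le16\omega(v)/g(v)$.

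\begin{lemma}\label{lemma-generic}
Let $(\mc{C},\varphi,\omega)$ be a cover of degree at most $\Delta$, let $q\in\{d+1,d+2\}$ and let $R\ge1$. The multipliers can be chosen so that $g>0$ and the following holds for every cell $Q$.
\begin{itemize}
\item[(a)] For every $r>0$, the sum of $\omega(v)^d$ over all $v\in V(Q)$ with $g(v)\le r$ is at most $Cr^{q-1}\omega[Q]$.
\item[(b)] At most $CR^{q-1}\omega[Q]$ vertices $v\in V(Q)$ satisfy $g(v)\le R\omega(v)$.
\end{itemize}
\end{lemma}
\begin{proof}
Choose the multipliers independently and uniformly. Then $g>0$ almost surely. Fix a cell $Q$, and for each $v\in V(Q)$ fix an edge $e_v\in E_v\cap Q$. Since $g(e_v)\le g(v)$, it suffices to prove (a) and (b) with $g(e_v)$ in place of $g(v)$.

For a tuple $T=(P_0,\ldots,P_{q-1})$ of distinct cells meeting $Q$, define points of $\bb{R}^{q-1}$ by
$$\zeta_T=\Bigl(\ln\frac{a_{P_0}}{a_{P_l}}\Bigr)_{l=1}^{q-1},\qquad z_T(e)=\Bigl(\ln\frac{\varphi_{P_l}(e)}{\varphi_{P_0}(e)}\Bigr)_{l=1}^{q-1},$$
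the latter only if all of $\varphi_{P_0}(e),\ldots,\varphi_{P_{q-1}}(e)$ are positive.
There are at most $C$ tuples, and each $\zeta_T$ has density at most $2^{q-1}$.
If $e\in Q$ and $g(e)\le r\le\frac12$, then $\ln x_1(e)-\ln x_q(e)\le2r$, and thus $\|z_T(e)-\zeta_T\|\le2r$ for some $T$.

It follows that $\Pr[g(e)\le r]\le Cr^{q-1}$ for all $r>0$. As $q-1\ge d$, the expected number of vertices in (b) is at most $CR^{q-1}\omega[Q]$.
Next, let $\nu_T$ be the measure that puts mass $\omega(v)^d$ at $z_T(e_v)$, for all $v\in V(Q)$ for which this point is defined.
By the weak-type Hardy--Littlewood maximal inequality, the set of points $\zeta$ such that for some $r>0$ the ball of radius $r$ around $\zeta$ has $\nu_T$-measure greater than $\lambda r^{q-1}\omega[Q]$ has Lebesgue measure at most $C/\lambda$.
Statement (a) is trivial for $r>\frac12$.

Hence, if the constants in (a) and (b) are large enough, then the probability that one of them fails for $Q$ is at most $1/(3\Delta^2)$.
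This event depends only on the multipliers of the cells meeting $Q$, so it is independent of the events of all cells that are not close to $Q$. The Lov\'asz Local Lemma finishes the proof.
\end{proof}

We now project twice and magnify the result $N$ times. It is important that the degree drops from $\Delta$ to $\Delta_0$ in the process.

\begin{lemma}\label{lemma-zoom}
Let $(\mc{C},\varphi,\omega)$ be a cover of degree at most $\Delta$. There exist functions $y_Q,\psi_Q:E\to[0,1]$ vanishing outside $Q$, for $Q\in\mc{C}$, a function $\rho:E\to\bb{R}$, and a cover $(\mc{P},\beta,\omega')$ of degree at most $\Delta_0$ with $\omega'\ge\min(1,2\omega)$, such that the following holds. Let $Z=\{v:\omega'(v)=1\}$ and
$$\dist(e,e')=\max\bigl(\|y(e)-y(e')\|,\ \|\psi(e)-\psi(e')\|,\ |\rho(e)-\rho(e')|\bigr).$$
\begin{itemize}
\item[(a)] For every edge $e$, we have $\|y(e)\|=\|\psi(e)\|=1$, and $\psi(e)$ has at most $d$ non-zero coordinates. If a coordinate of $y(e)$ lies in $(0,\frac14)$, then $\rho(e)<1$.
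\item[(b)] Every cell of $\mc{P}$ has diameter less than $1/N$ with respect to $\dist$. In particular, it is contained in a cell of $\mc{C}$.
\item[(c)] For every $Q\in\mc{C}$ and $x\in\bb{Z}$, at most $K$ cells of $\mc{P}$ contain an edge $e\in Q$ with $\lfloor\rho(e)\rfloor=x$.
\item[(d)] For every $Q\in\mc{C}$, we have $|Z\cap V(Q)|\le CN^d\omega[Q]$, and $\omega'[P]\le CN^d\omega[Q]$ for each $P\in\mc{P}$ contained in $Q$.
\item[(e)] Call $P\in\mc{P}$ \emph{shallow} if $\rho\le2$ on $P$. For every $Q\in\mc{C}$, the sum of $\omega'[P]$ over all shallow cells $P\subseteq Q$ is at most $CN^d\omega[Q]$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $y$ be a $(d+2)$-projection of $\varphi$ given by Lemma~\ref{lemma-generic}, let $g_1$ be its gap, and let $\omega_1(v)=\min(1,16\omega(v)/g_1(v))\ge\omega(v)$. Then $(\mc{C},y,\omega_1)$ is a cover. Grouping the vertices with $2^{-l-1}<g_1(v)\le2^{-l}$, we get
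$$\omega_1[Q]\le C\sum_{l\ge-1}2^{ld}\,2^{-l(d+1)}\omega[Q]\le C\omega[Q].$$
Let $\psi$ be a $(d+1)$-projection of $y$ given by Lemma~\ref{lemma-generic} with $R=64C_1N$, where $C_1\ge1$ is specified below and depends only on $d$. Let $g$ be its gap and let $\rho=-\ln g$.
The vector $y(e)$ has at most $d+1$ non-zero coordinates. If one of them is less than $\frac14$, then $x_{d+1}(e)<\frac12$ and $g(e)>\frac12$. This proves (a).

Color the cells of $\mc{C}$ by $\Delta^2$ colors so that distinct close cells have different colors.
Assign to the colors vectors of $\bb{R}^{2d+2}$, any $2d+2$ of which are linearly independent, and let $p_Q$ be the vector of the color of $Q$. Define $\Theta:E\to\bb{R}^{4d+5}$ by
$$\Theta(e)=\Bigl(\sum_Qy_Q(e)p_Q,\ \sum_Q\psi_Q(e)p_Q,\ \rho(e)\Bigr).$$
If $e$ and $e'$ lie in a common cell, then at most $2d+2$ cells contribute to $\Theta(e)$ or $\Theta(e')$, and they have different colors. Hence, if the vectors are suitably scaled, there is $C_1$ depending only on $d$ such that
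\begin{equation}\label{eq:bilip}
\dist(e,e')\le\|\Theta(e)-\Theta(e')\|\le C_1\dist(e,e')
\end{equation}
for all edges $e,e'$ lying in a common cell. This includes all pairs with $\dist(e,e')<1$.

For $z\in\bb{Z}^{4d+5}$, let $\beta_z(e)=\min_l b(2N\Theta_l(e)-z_l)$. By (\ref{eq:bilip}), two edges of the support of $\beta_z$ are at distance either less than $1/N$ or at least $1$.
The support thus splits into classes of diameter less than $1/N$, with different classes at distance at least $1$, and each $Q\in\mc{C}$ meets at most one class.
Let $\mc{P}$ consist of these classes for all $z$, and for such a class $P$ let $\beta_P$ equal $\beta_z$ on $P$ and $0$ elsewhere. Let
$$\omega'(v)=\min\bigl(1,R\omega_1(v)/g(v)\bigr).$$
If $\omega'(v)<1$, then by (\ref{eq:lip}) the diameter of $E_v$ is at most $16\omega_1(v)/g(v)<1$. Thus $E_v$ meets at most one class for each $z$, and $\nabla\beta_P(v)\le4NC_1\cdot16\omega_1(v)/g(v)=\omega'(v)$.
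Therefore $(\mc{P},\beta,\omega')$ is a cover.
A class of $z$ meets a class of $z'$ only if $\|z-z'\|\le1$, and then it meets only one. So the degree is at most $\Delta_0$.
Statement (b) is clear, and (c) holds since the first $4d+4$ coordinates of $\Theta$ are bounded by $C$.

The first part of (d) is Lemma~\ref{lemma-generic}(b). For the second, let $r$ be the value of $g$ on some edge of $P$. Each $v\in V(P)\setminus Z$ satisfies $r/2\le g(v)\le2r$ by (\ref{eq:small}) and (b). Lemma~\ref{lemma-generic}(a) gives
$$\omega'[P]\le|Z\cap V(Q)|+(2R/r)^d\,C(2r)^d\omega_1[Q]\le CN^d\omega[Q].$$

To prove (e), let $T=\{e\in Q:\rho(e)\le2\}$. By (\ref{eq:lip}) and (\ref{eq:bilip}), $\Theta$ is a $C$-Lipschitz function of $y$ on $T$.
The vectors $y(e)$ for $e\in Q$ lie in a union of at most $C$ unit cubes of dimension $d$, because one coordinate is $1$ and at most $d$ others are non-zero.
For a vertex $v\in V(T)$, the set $E_v\cap T$ can therefore be divided into at most $C(1+N\omega_1(v))^d$ sets whose images under $\Theta$ have diameter at most $1/N$. Each of them meets at most $C$ cells of $\mc{P}$.
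Moreover, $\omega'(v)\le\min(1,CN\omega_1(v))$. The contribution of $v$ to the sum in (e) is thus at most $C(N\omega_1(v))^d$, and (e) follows.
\end{proof}

Magnification may increase the load of a cell by a factor of $CN^d$. We compensate for this using separators. Let
$$m=\lceil(2d+4)\log_2N\rceil+1,\qquad\delta=2^{1-m},$$
so that $\sqrt\delta\le N^{-d-2}$. For $x\in\bb{R}/\bb{Z}$, let $|x|$ denote its distance from $0$.

\begin{lemma}\label{lemma-scatter}
For every $\mu:V\to[0,1]$ there exists $h:E\to\bb{R}/\bb{Z}$ such that $\sum_v\nabla h(v)^d\le KD$ and every arc $I$ of length $\delta$ satisfies
$$\mu\bigl(V(h^{-1}(I))\bigr)\le4\sqrt\delta\,\mu(V)+KD.$$
\end{lemma}
\begin{proof}
We can assume that $\alpha\delta\mu(V)\ge2\cdot4^dD$, as otherwise a constant function works. Fix an edge $e_v\in E_v$ for each $v$.
We construct functions $f_1,f_2,\ldots:E\to[0,1]$ one by one. At each moment, the distance of vertices $u$ and $v$ means the maximum of $|f_l(e_u)-f_l(e_v)|$ over the functions constructed so far (initially $0$).

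Suppose that some $S\subseteq V$ has diameter less than $\frac12$ and $\mu(S)>\delta\mu(V)$. Take $X,Y\subseteq S$ and $\gamma$ as in the definition of $(d,D,\alpha)$-separators, for the restriction of $\mu$ to $S$.
Let $f(e)$ be the least $\gamma$-weight of a path from $X$ to an end of $e$, truncated at $1$. Then $\nabla f\le\gamma$.
We have $f(e_u)\le\gamma(u)$ for $u\in X$ and $f(e_v)\ge1-\gamma(v)$ for $v\in Y$, and at most $4^dD$ vertices have $\gamma\ge\frac14$.
Adding $f$ to our list thus increases the $\mu\times\mu$-measure of the pairs at distance at least $\frac12$ by at least $(\alpha\delta\mu(V)/2)^2$.

Hence, after $J\le4/(\alpha\delta)^2$ steps no such set $S$ exists. The pairs at distance less than $\frac14$ then have measure at most $\delta\mu(V)^2$.
Let $h=\sum_l\xi_lf_l$ modulo $1$, where the $\xi_l$ are independent and uniform in $[0,4]$. Then $\sum_v\nabla h(v)^d\le(4J)^dD$.
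If $u$ and $v$ are at distance at least $\frac14$, then $h(e_u)-h(e_v)$ has density at most $2$, and $|h(e_u)-h(e_v)|\le3\delta$ with probability at most $12\delta$.
We can therefore fix $h$ so that the pairs with $|h(e_u)-h(e_v)|\le3\delta$ have measure at most $13\delta\mu(V)^2$.
For each arc of length $3\delta$, the vertices $v$ with $h(e_v)$ in this arc then have measure at most $4\sqrt\delta\mu(V)$.
The lemma follows, since at most $KD$ vertices have $\nabla h(v)>\delta$.
\end{proof}

Cutting each cell into $2^m$ pieces according to its function $h$ would make the degree depend on $m$. To avoid this, we cut a cell finely only at its center, and more and more coarsely towards its boundary.

\begin{lemma}\label{lemma-split}
There is a number $\Lambda=KD$ with the following property. Let $(\mc{P},\beta,\omega)$ be a cover of degree at most $\Delta_0$ whose cells have loads at most $N^{d+1}\Lambda$.
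Then there exists a cover $(\mc{C},\varphi,\omega')$ of degree at most $\Delta$, with $\omega'\ge\omega$, whose cells have loads at most $\Lambda$. Each of its cells is a \emph{child} of one cell $P\in\mc{P}$ that contains it, and
\begin{itemize}
\item[(a)] $P$ has at most $K$ children, and each edge $e$ with $\beta_P(e)=1$ lies in one of them;
\item[(b)] the loads of the children of $P$ sum to at most $(\log N)^C\sum\omega[R]$, where the last sum is over the cells $R\in\mc{P}$ close to $P$.
\end{itemize}
\end{lemma}
\begin{proof}
Call $P\in\mc{P}$ \emph{heavy} if $\omega[P]\ge K_1D$, where $K_1$ is chosen below. For heavy $P$, let $h_P$ be given by Lemma~\ref{lemma-scatter} for the restriction of $\omega^d$ to $V(P)$. For the other cells, let $h_P=0$.
For $0\le s\le m$ and $0\le j<2^s$, let
$$\chi_{P,s,j}(e)=\min\bigl(b(m\beta_P(e)-s),\ b(2^s|h_P(e)-j2^{-s}|)\bigr).$$
For fixed $P$, one of these functions equals $1$ at any given edge, and the support of each meets at most $20$ of the supports. Outside $P$, the function $\chi_{P,0,0}$ equals $1$ and the others vanish.

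Given $P$, choose a pair $(s_R,j_R)$ for each cell $R$ meeting $P$, with $s_P=m$, and consider the function
$$\min\Bigl(\beta_P,\ \min_R\chi_{R,s_R,j_R}\Bigr).$$
The non-zero functions of this form constitute $\varphi$, and their supports are the children of $P$. Statement (a) is immediate.
Suppose that a given child of $P$ meets a child of $P'$. There are at most $\Delta_0$ possibilities for $P'$. For each $R$ meeting $P'$, there are at most $20$ possibilities for its pair if $R$ meets $P$, and only one otherwise. Hence the degree is at most $\Delta$. We obtain a cover by setting
$$\omega'(v)=\min\Bigl(1,\ 2m\omega(v)+2^{m+1}\sum_{R:\,v\in V(R)}\nabla h_R(v)\Bigr).$$

Fix $P$, let $\gamma$ be the sum of $\nabla h_R$ over all cells $R$ close to $P$, and let $\eta=\sum_v\gamma(v)^d$. Then $\eta\le KD$, and $\eta=0$ unless a heavy cell is close to $P$.
If $v\in V(P)$ and $\omega(v)<1$, then every $R$ with $v\in V(R)$ is close to $P$ by (\ref{eq:small}). Thus for all $v\in V(P)$,
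\begin{equation}\label{eq:newsize}
\omega'(v)^d\le Cm^d\omega(v)^d+K\gamma(v)^d.
\end{equation}
A vertex with $\gamma(v)\le2^{-m}$ is incident with edges of at most $(4m+4)^{\Delta_0}$ children of $P$, since for each $R$ and $s_R$ at most four values of $j_R$ are possible. The number of the other vertices is at most $2^{md}\eta$.
So the loads of the children of $P$ sum to at most $(\log N)^C\omega[P]+K\eta$. The last term is at most $K_1D$ for some $K_1$ depending only on $d$, $\alpha$ and $M$, and with this choice (b) holds.

A child of $P$ is mapped by $h_P$ into an arc of length $\delta$. By (\ref{eq:newsize}), together with Lemma~\ref{lemma-scatter} if $P$ is heavy, its load is at most
$$Cm^d\sqrt\delta\,N^{d+1}\Lambda+K_2D\le Cm^d\Lambda/N+K_2D,$$
where $K_2$ depends only on $d$, $\alpha$ and $M$. As $N$ is large, this is at most $\Lambda$ for $\Lambda=2K_2D$.
\end{proof}

\section{Barriers and partitions}\label{sec-main}

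We define an infinite sequence of covers $(\mc{C}_n,\varphi_n,\omega_n)$ of degree at most $\Delta$ whose cells have loads at most $\Lambda$.
The only cell of $\mc{C}_0$ is $E$, and $\omega_0$ is a sufficiently small positive constant. To obtain the next cover, we apply Lemma~\ref{lemma-zoom} and then Lemma~\ref{lemma-split}; this is possible by parts (b) and (d) of Lemma~\ref{lemma-zoom}.
We denote the objects that Lemma~\ref{lemma-zoom} produces from $\mc{C}_n$ by $\mc{P}_n$, $Z_n$, $\rho_n$ and $\dist_n$, and by $y_Q$ and $\psi_Q$ for $Q\in\mc{C}_n$.
We have $Z_0\subseteq Z_1\subseteq\ldots$, and for large $n$ we have $\omega_n=1$ and $Z_n=V$. Furthermore, by (\ref{eq:small}),
\begin{equation}\label{eq:fine}
\text{the cells of $\mc{C}_{n+1}$ and the sets $E_v$ for $v\notin Z_n$ have $\dist_n$-diameter less than $1/N$.}
\end{equation}

A set $U\subseteq E$ \emph{splits} a set $S\subseteq E$ if $S$ meets both $U$ and $E\setminus U$.
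A \emph{barrier at level $n$} is a pair $(U,\mc{S})$, where $U\subseteq E$ and $\mc{S}\subseteq\mc{C}_n$ contains all cells of $\mc{C}_n$ split by $U$.
Its \emph{zone} is $\bigcup\mc{S}$ and its \emph{weight} is $\sum_{Q\in\mc{S}}\omega_n[Q]$. A vertex $v$ is \emph{exceptional} if $U$ splits $E_v$, but $E_v$ is disjoint from the zone.
By Lemma~\ref{lemma-zoom}(d), a barrier of weight $W$ satisfies
\begin{equation}\label{eq:pinned}
\Bigl|Z_n\cap V\Bigl(\bigcup\mc{S}\Bigr)\Bigr|\le KW.
\end{equation}

\begin{lemma}\label{lemma-branch}
Let $(U,\mc{S})$ be a barrier at level $n$ of weight $W$ with $x$ exceptional vertices. There exist $M$ barriers $(U',\mc{S}')$ at level $n+1$ whose zones are pairwise disjoint subsets of $\bigcup\mc{S}$, such that each of them has weight at most $M^{d-1+\eps}W$, has at most $x+KW$ exceptional vertices, and satisfies $U\setminus\bigcup\mc{S}\subseteq U'\subseteq U$.
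\end{lemma}
\begin{proof}
Let $f(e)$ be the maximum of $y_Q(e)$ over all cells $Q\in\mc{C}_n$ contained in $U$, or $0$ if there are none. Then $f=0$ outside $U$ and $f=1$ on $U\setminus\bigcup\mc{S}$.
For $1\le l\le2M$, let $U_l=\{e:f(e)>2l/N\}$, and let $\mc{S}_l$ consist of the children of all cells of $\mc{P}_n$ split by $U_l$. Then $(U_l,\mc{S}_l)$ is a barrier at level $n+1$, and $U\setminus\bigcup\mc{S}\subseteq U_l\subseteq U$.

Suppose that $U_l$ splits $P\in\mc{P}_n$. The values of $f$ on $P$ lie strictly between $(2l-1)/N$ and $(2l+1)/N$. Hence the $2M$ zones are disjoint, and $0<f(e)<\frac14$ for $e\in P$.
Fix $e\in P$ and a cell $Q\in\mc{C}_n$ with $y_Q(e)=1$. Since $f(e)>0$ we have $e\in U$, and since $f(e)<1$ we have $Q\not\subseteq U$. Thus $Q\in\mc{S}$. Also $\rho_n(e)<1$ by Lemma~\ref{lemma-zoom}(a).
The cells of $\mc{P}_n$ close to $P$ lie within distance $3/N$ of $e$, so they are shallow and contained in $Q$.
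In particular, the new zones are subsets of $\bigcup\mc{S}$.
By Lemmas~\ref{lemma-split}(b) and~\ref{lemma-zoom}(e), the weights of the $2M$ barriers sum to at most $(\log N)^CN^dW$.
We keep the $M$ lightest ones. Each has weight at most $(\log N)^CN^dW/M\le M^{d-1+\eps}W$, as $M$ is large.

Finally, let $v$ be exceptional for $(U_l,\mc{S}_l)$. Take $e\in E_v$ and $P\in\mc{P}_n$ with $\beta_P(e)=1$. If $v\notin Z_n$, then $E_v\subseteq P$, so $U_l$ splits $P$ and $e$ lies in a cell of $\mc{S}_l$, which is a contradiction.
Hence $v\in Z_n$. Either $v$ is counted in (\ref{eq:pinned}), or $U$ and $U_l$ agree on $E_v$ and $v$ is exceptional for $(U,\mc{S})$.
\end{proof}

For $Q\in\mc{C}_n$, let $Q^+$ be the union of the cells of $\mc{C}_n$ that meet $Q$, and $Q^{++}$ the union of those close to $Q$.
The set $Q^+$ together with the cells it splits is a barrier of weight at most $\Delta^2\Lambda$, whose zone is contained in $Q^{++}\setminus Q$. Its exceptional vertices lie in $V(Q^+)$ and have $\omega_n=1$ by (\ref{eq:small}), so there are at most $\Delta\Lambda$ of them.
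Let $s$ be the least integer with $M^s\ge k$. Applying Lemma~\ref{lemma-branch} in $s$ rounds, we obtain $k$ barriers
$$(U_i(Q),\mc{S}_i(Q)),\qquad1\le i\le k,$$
at level $n+s$. Their zones are pairwise disjoint subsets of $Q^{++}$, and $Q\subseteq U_i(Q)\subseteq Q^+$. For each of them, both the weight and the number of exceptional vertices are at most $KDk^{d-1+\eps}$.

We refer to $1,\ldots,k$ as colors. A cell $P$ \emph{requests} the color $i$ if $P\in\mc{S}_i(Q)$ for some $Q$. An edge lies in $Q^{++}$ for at most $\Delta^3$ cells $Q$ of a given level, so each cell requests at most $\Delta^3$ colors.

Let $r=\Delta^3+d-1$. We can assume that $N>6(r+1)$. By induction on the level, we assign to each cell $Q$ an ordered list $L(Q)$ of at most $r$ colors. At level $0$, the list consists of the requested colors.
Suppose that the lists at level $n$ are defined. For an edge $e$, let $\Gamma_n(e)$ be the set of colors $i$ such that for some $Q\in\mc{C}_n$ and some $j$, the $j$-th color of $L(Q)$ is $i$ and
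$$\Bigl|\psi_Q(e)-\frac j{r+1}\Bigr|\le\frac2N.$$
At most $d-1$ coordinates of $\psi(e)$ lie strictly between $0$ and $1$, and each is within $3/N$ of at most one of the numbers $j/(r+1)$. Therefore
\begin{equation}\label{eq:few}
\Bigl|\bigcup_{e\in S}\Gamma_n(e)\Bigr|\le d-1\quad\text{whenever $S$ has $\dist_n$-diameter less than $1/N$.}
\end{equation}
For $P\in\mc{C}_{n+1}$, let $L(P)$ consist of the colors requested by $P$ and the colors in $\bigcup_{e\in P}\Gamma_n(e)$. By (\ref{eq:fine}) and (\ref{eq:few}), there are at most $r$ of them.

An edge has \emph{rank} $n$ if it has an end in $Z_{n+1}$, but none in $Z_n$. Let
\begin{align*}
F_i&=\bigcup_{n\ge0}\{e\in E:\text{$e$ has rank $n$ and }i\in\Gamma_n(e)\},\\
A_i&=\bigcup_{n\ge0}\{v\in Z_{n+1}\setminus Z_n:i\in\Gamma_n(e)\text{ for some }e\in E_v\}.
\end{align*}
By (\ref{eq:fine}) and (\ref{eq:few}), each edge lies in at most $d-1$ of the sets $F_i$, and each vertex in at most $d-1$ of the sets $A_i$. Every edge of $F_i$ has an end in $A_i$, so $G-A_i$ is a subgraph of $G-F_i$.

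For the rest of this section, fix $i$ and let $H=G-F_i$. It remains to bound $\tw(H)$. For $X\subseteq V$, let $B(X)$ be the set of edges of $H$ with an end in $X$. We identify components with their vertex sets.
The next lemma shows that a band reserved for the color $i$ can be crossed in $H$ only through the vertices that were removed when it was reserved.

\begin{lemma}\label{lemma-protect}
Let $Q\in\mc{C}_n$ be a cell with $i\in L(Q)$, and let $X$ be a component of $H-Z_n$. If $\psi_Q=1$ on some edge of $B(X)$, then $B(X)\subseteq Q$.
\end{lemma}
\begin{proof}
We use downward induction on $n$. For large $n$ there are no components.
Let $i$ be the $j$-th color of $L(Q)$ and let $\tau=j/(r+1)$. Suppose that $B(X)\not\subseteq Q$, so that $\psi_Q$ takes both values $0$ and $1$ on $B(X)$.
Since $X$ is connected, (\ref{eq:fine}) gives an edge $e\in B(X)$ with $|\psi_Q(e)-\tau|\le1/N$. Let $v\in X$ be an end of $e$.

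If $v\in Z_{n+1}$, then let $X'=\{v\}$. Otherwise, let $X'\subseteq X$ be the component of $H-Z_{n+1}$ containing $v$. In the latter case, take $P\in\mc{C}_{n+1}$ with $\psi_P(e)=1$. Since $e\in P$ and $i\in\Gamma_n(e)$, we have $i\in L(P)$, and $B(X')\subseteq P$ by the induction hypothesis.
In both cases, (\ref{eq:fine}) shows that $|\psi_Q-\tau|\le2/N$ on $B(X')$.

It follows that $X'\ne X$, so $H$ has an edge $e'$ between $X'$ and $X\setminus X'$. This edge has an end in $Z_{n+1}$ and none in $Z_n$, and $i\in\Gamma_n(e')$. Thus $e'\in F_i$, which is a contradiction.
\end{proof}

For $S\subseteq E(H)$, let $\partial S$ be the set of vertices incident both with an edge of $S$ and with an edge of $E(H)\setminus S$.

\begin{lemma}\label{lemma-disk}
For every $n$ and $Q\in\mc{C}_n$, there exists $T(Q)\subseteq E(H)$ such that $Q\cap E(H)\subseteq T(Q)\subseteq Q^{++}$ and $|\partial T(Q)|\le KDk^{d-1+\eps}$.
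\end{lemma}
\begin{proof}
Let $(U,\mc{S})=(U_i(Q),\mc{S}_i(Q))$. Consider a component $X$ of $H-Z_{n+s}$ such that $U$ splits $B(X)$. Then $U$ splits a pair $\{e,e'\}$ of edges of $H$ with a common end in $X$.
Take $P\in\mc{C}_{n+s}$ with $\psi_P(e)=1$. By (\ref{eq:fine}) we have $e'\in P$, so $P\in\mc{S}$. Hence $P$ requests $i$, and $B(X)\subseteq P$ by Lemma~\ref{lemma-protect}.

Let $T(Q)$ be the union of $U\cap E(H)$ and the sets $B(X)$ for all such components $X$. Then $\partial T(Q)\subseteq Z_{n+s}$, and $T(Q)$ differs from $U\cap E(H)$ only inside the zone.
Each vertex of $\partial T(Q)$ is therefore either exceptional or counted in (\ref{eq:pinned}).
\end{proof}

Recall that a \emph{bramble} is a family of connected vertex sets any two of which intersect or are joined by an edge. Its \emph{order} is the least size of a set meeting all its members.
Seymour and Thomas~\cite{st} proved that every graph $H$ has a bramble of order $\tw(H)+1$.

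\begin{proof}[Proof of Theorem~\ref{thm-main}]
Choose $w=KDk^{d-1+\eps}$ so that $w\ge\Delta^2\Lambda$ and so that $|\partial T(Q)|\le w$ and $|Z_n\cap V(Q^{++})|\le w$ for all $n$ and $Q\in\mc{C}_n$.
For $Q\in\mc{C}_n$ and $x\in\bb{Z}$, let $\mc{L}_x(Q)$ be the set of cells of $\mc{C}_{n+1}$ that contain an edge $e\in Q^{++}$ with $\lfloor\rho_n(e)\rfloor=x$.
By Lemmas~\ref{lemma-zoom}(c) and~\ref{lemma-split}(a), we have $|\mc{L}_x(Q)|\le K_3$ for some $K_3\ge1$ depending only on $d$, $\alpha$ and $M$.
Suppose for a contradiction that $H$ has a bramble of order $\theta>9K_3w$.

Call $S\subseteq E(H)$ \emph{big} if some member of the bramble meets $V(S)$ and avoids $\partial S$. This member and all its neighbors then lie in $V(S)$, so every member meets $V(S)$. This has two consequences.
First, a big set $S$ satisfies $|V(S)|\ge\theta$. Second, if a big set $S$ is contained in $S_1\cup\ldots\cup S_l$ and $\sum_j|\partial S_j|<\theta$, then some $S_j$ is big, as we see by considering a member that avoids all the sets $\partial S_j$.

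For the cell $Q$ of $\mc{C}_0$, the set $T(Q)=E(H)$ is big. If $\omega_n=1$ and $Q\in\mc{C}_n$, then $|V(T(Q))|\le\Delta^2\Lambda$, and $T(Q)$ is not big.
Hence there are $n$ and $Q\in\mc{C}_n$ such that $T(Q)$ is big, but $T(P)$ is not big for any $P\in\mc{C}_{n+1}$. Let
$$Y_x=T(Q)\cap\bigcup_{x'\le x}\ \bigcup_{P\in\mc{L}_{x'}(Q)}T(P).$$
The set $Y_x$ contains all edges $e\in T(Q)$ with $\rho_n(e)<x+1$. It is empty for small $x$ and equal to $T(Q)$ for large $x$.

We claim that $|\partial Y_x|\le4K_3w$. A vertex $v\in\partial Y_x\setminus\partial T(Q)$ is incident with edges $e\in Y_x$ and $e'\in T(Q)\setminus Y_x$. We have $e\in T(P)$ for some $P\in\mc{L}_{x'}(Q)$ with $x'\le x$, and then $v\in\partial T(P)$.
At most $2K_3w$ vertices arise in this way with $x'\ge x-1$. If $x'\le x-2$, then $\rho_n(e)<x$ by (\ref{eq:fine}), because $e\in P^{++}$, while $\rho_n(e')\ge x+1$. Thus $v\in Z_n\cap V(Q^{++})$, and the claim follows.

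Let $x$ be the least integer such that $Y_x$ is big. This set is contained in the union of $Y_{x-1}$ and the sets $T(P)$ for $P\in\mc{L}_x(Q)$. None of them is big, and their boundaries have total size at most $5K_3w<\theta$. This contradiction shows that $\tw(H)\le9K_3w$, as required.
\end{proof}

\section{Partitions of graphs excluding a minor}\label{sec-minor}

The following lemma combines known techniques. These are the duality between metrics and flows of Biswal, Lee and Rao~\cite{blr}, the passage from flows to minors used in~\cite{kl,bkllm}, and padded decompositions. See~\cite{ks} for closely related eigenvalue bounds. We include a proof because we need arbitrary weights $\mu$.

We use a theorem of Conroy and Filtser~\cite{cf}. If a $K_t$-minor-free graph has positive edge lengths and $a>0$, then there is a random partition of its vertices into sets of diameter at most $a$, measured in the whole graph, with the following property. For every $\eta$ smaller than an absolute constant, each ball of radius $\eta a$ lies in one part with probability at least $1-O(\eta\log t)$.

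\begin{lemma}\label{lemma-minorsep}
Every $K_t$-minor-free graph $G$ has $(2,O(t^2\log^2t),\frac1{256})$-separators.
\end{lemma}
\begin{proof}
We can assume that $\mu$ is a probability measure. Let $x$ and $y$ be independent random vertices with distribution $\mu$.
For $\omega:V(G)\to[0,\infty)$, let $d_\omega(x,y)$ be the least $\omega$-weight of a path from $x$ to $y$. Let $R=15t$. We first find $\omega$ with $\|\omega\|_2\le R$ and $\bb{E}\min(1,d_\omega(x,y))\ge\frac18$.

Suppose that there is none. By the minimax theorem, there is a randomized rule that for each pair $(x,y)$ either fails or returns a path from $x$ to $y$, such that
$$\Pr[\text{failure}]+R\|p\|_2<\tfrac18,$$
where $p(v)$ is the probability that a path containing $v$ is returned.
Call $x$ \emph{good} if the probability of failure given $x$ is at most $\frac14$. The good vertices have measure at least $\frac12$; let $\mu'$ be $\mu$ conditioned on them.
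For good $x$ and $x'$, sample $z$ from $\mu$ and apply the rule to $(x,z)$ and $(x',z)$, conditioning on the event that both attempts succeed. This event has probability at least $\frac12$. Let $T(x,x')$ be the union of the two paths.
If $x$ and $x'$ are sampled independently from $\mu'$, then $v\in T(x,x')$ with probability at most $8p(v)$.

Let $J_0$ be a subcubic graph with at most $2t^2$ edges that has a $K_t$ minor and no isolated vertices, and let $J$ be obtained from $J_0$ by subdividing each edge twice.
Sample independently $x_u$ from $\mu'$ for each $u\in V(J)$, and then $T_{uu'}=T(x_u,x_{u'})$ for each $uu'\in E(J)$.
For two edges $e,f$ of $J$ without a common end, $T_e$ and $T_f$ intersect with probability at most $64\|p\|_2^2<1/R^2$. Each such event is independent of all but at most $72t^2$ others. By the Local Lemma, we can avoid them all.
For $u\in V(J_0)$, let $S_u$ be the union of $T_e$ over the edges $e$ of $J$ incident with $u$. These subgraphs are connected and pairwise disjoint.
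If $e$ is the middle edge of the path replacing an edge $uu'$ of $J_0$, then $T_e$ meets $S_u$ and $S_{u'}$, and it avoids the other subgraphs $S_{u''}$ as well as $T_f$ for the other middle edges $f$. Hence $J_0$ is a minor of $G$, which is a contradiction.

So $\omega$ exists. Increasing it slightly, we can assume that it is positive and $\|\omega\|_2\le2R$.
If the set $\{v:\omega(v)\ge\frac1{64}\}$ has measure at least $\frac1{64}$, then we use it as both $X$ and $Y$, with $\gamma=\min(1,64\omega)$.
Otherwise, give each edge $uv$ the length $(\omega(u)+\omega(v))/2$, and let $d'$ be the resulting metric. Then $d_\omega(x,y)\le d'(x,y)+\frac1{64}$ with probability at least $1-\frac1{32}$, and consequently $d'(x,y)>\frac1{32}$ with probability at least $\frac1{32}$.

Apply the theorem of Conroy and Filtser with $a=\frac1{32}$. Call a vertex \emph{padded} if the ball of radius $r$ around it lies in one part, where $r=\Omega(1/\log t)$ is chosen so that each vertex is padded with probability at least $1-\frac1{128}$.
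Assign each part to one of two sides at random, and let $X$ and $Y$ be the sets of padded vertices on the two sides. Then $\bb{E}[\mu(X)\mu(Y)]\ge\frac14(\frac1{32}-\frac2{128})=\frac1{256}$.
For a suitable outcome both sets have measure at least $\frac1{256}$, and $\gamma=\min(1,\omega/r)$ is the required separator.
\end{proof}

For very large $k$ we follow the approach of~\cite{devos,dhk}, taking care that the large constants of the structure theorem enter only additively.
Recall that a \emph{layering} is an ordered partition of the vertex set such that the ends of each edge lie in the same or in consecutive parts.
Dujmovi\'c, Morin and Wood~\cite{dmw} proved that a graph of Euler genus $g$ has a layering and a tree decomposition such that each bag has at most $2g+3$ vertices in each layer.

\begin{lemma}\label{lemma-largek}
There is an absolute constant $a$ such that $w(t,k)=O(t^2k+t^a)$.
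\end{lemma}
\begin{proof}
We can assume that $t\ge5$. By~\cite{gsw}, there is $f=t^{O(1)}$ such that every $K_t$-minor-free graph $G$ is obtained by clique-sums from graphs $H$ of the following form.
After deleting at most $f$ \emph{apex} vertices, $H$ is the union of a graph $H_0$ embedded in a surface in which $K_t$ does not embed and of at most $t^2$ disjoint \emph{vortices}.
A vortex meets $H_0$ in vertices $u_1,\ldots,u_l$ that appear in this order on a face, and it has a path decomposition $B_1,\ldots,B_l$ of width at most $f$ with $u_j\in B_j$.

For each vortex, add the path $u_1\ldots u_l$ to $H_0$. Add also one new vertex adjacent to the vertices $u_j$ of all vortices. The resulting graph has Euler genus $g=O(t^2)$, so it has a layering and a tree decomposition as above.
All vertices $u_j$ lie in three consecutive layers. Merge these layers, put the remaining vertices of the vortices in the merged layer, and add $B_j$ to every bag containing $u_j$.
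This gives a layering and a tree decomposition of $H$ without its apex vertices. Each bag has $O(t^2f)$ vertices in the merged layer and $O(t^2)$ vertices in any other layer.
Color the layers cyclically by $k$ colors and the apex vertices arbitrarily. Deleting a color class from $H$ then leaves tree-width $O(t^2k+t^2f)$. The case $k=2$ also shows that the cliques of $H$ have size $O(t^2f)$.

Root the tree of clique-sums and let each vertex of $G$ take its color from the graph $H$ closest to the root that contains it. This changes the coloring of each $H$ only on one clique, so the bound $O(t^2k+t^2f)$ persists. It remains to note that clique-sums do not increase tree-width.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-minor}]
If $k\ge t^a$, then $w(t,k)=O(t^2k)$ by Lemma~\ref{lemma-largek}. If $k<t^a$, then Lemma~\ref{lemma-minorsep} and Theorem~\ref{thm-main}, applied with $\eps/(2a)$, give
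$$w(t,k)=O\bigl(t^2\log^2t\cdot k^{1+\eps/(2a)}\bigr)=O(t^{2+\eps}k).$$

For the lower bound we use graphs of bounded genus with large separators, in the spirit of~\cite{ght}.
There is $\eta>0$ such that for every large even $m$, some cubic expander on $m$ vertices retains a component with at least $0.9m$ vertices after the deletion of any set of at most $10\eta m$ vertices.
Replace each of its vertices by an $L\times L$ grid, and each edge by $L$ edges that match a side of one grid to a side of the other in order, using three sides of each grid. The resulting graph $G$ has Euler genus $O(m)$, so it is $K_t$-minor-free for a suitable $m=\Theta(t^2)$.

Suppose that at most $\eta mL$ vertices are deleted from $G$. All but at most $10\eta m$ grids lose fewer than $L/10$ vertices. In each of these, the intact rows and columns form a connected subgraph with more than $0.9L^2$ vertices, and such subgraphs of adjacent grids are joined by an edge. Hence a component with more than half of all vertices remains.
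It follows that $\tw(G-A)+1+|A|>\eta mL$ for every $A\subseteq V(G)$.
If $k\ge2/\eta$, take $L=\lfloor\eta k/2\rfloor$. The smallest of the $k$ parts has at most $mL^2/k\le\eta mL/2$ vertices, and so $w(t,k)\ge\eta mL/2-1=\Omega(t^2k)$.

If $k<2/\eta$, take instead an expander of bounded degree on $m$ vertices in which any two disjoint sets of at least $m/20$ vertices are joined by an edge. For a suitable $m=\Theta(t^2)$, it has fewer than $\binom t2$ edges, and thus no $K_t$ minor.
Deleting the smallest part leaves at least $m/2$ vertices. The remaining graph has no balanced separation of order at most $m/10$, so its tree-width is $\Omega(t^2)$.
\end{proof}

\section{Balls and a hyperbolic tiling}\label{sec-geom}

Both remaining theorems rely on the following version of the standard argument for geometric separators; compare~\cite{mttv}.

\begin{lemma}\label{lemma-geom}
For every $m$ there is $\alpha>0$ with the following property. Let $G$ be a graph and let $S_v$, for $v\in V(G)$, be bounded infinite subsets of $\bb{R}^m$ such that the sets of adjacent vertices intersect. Suppose that every ball $B$ of radius $r>0$ satisfies
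$$\sum_{v:\,S_v\cap B\ne\emptyset}\min\bigl(1,\operatorname{diam}(S_v)/r\bigr)^p\le D,$$
where $D\ge1$. Then $G$ has $(p,2^pD,\alpha)$-separators.
\end{lemma}
\begin{proof}
Let $\alpha=1/(2l)$, where $l$ balls of radius $\frac12$ cover a ball of radius $2$. Let $\mu$ be a probability measure on $V(G)$. If $\mu(v)\ge\alpha$ for some $v$, then we take $X=Y=\{v\}$ and let $\gamma$ be the indicator function of $v$.
Otherwise, place the mass $\mu(v)$ at a point of $S_v$, using distinct points for distinct vertices. Consider a smallest closed ball of mass at least $\alpha$, and let $r>0$ be its radius. The concentric ball $B$ of radius $2r$ has mass at most $\frac12$.
Let $X$ consist of the vertices placed in the smaller ball and $Y$ of those placed outside $B$.
Let $\gamma(v)=\min(1,\operatorname{diam}(S_v)/r)$ if $S_v$ meets $B$, and $\gamma(v)=0$ otherwise. The sets along a path from $X$ to $Y$ form a chain that crosses an annulus of width $r$, so $\gamma$ is a fractional $X$--$Y$ separator. The assumption for $B$ gives $\sum_v\gamma(v)^p\le2^pD$.
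\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-balls}]
A ball of radius $r'$ that meets a ball $B$ of radius $r$ contains a ball of radius $\min(r,r')$ lying within distance $3r$ of the center of $B$. Comparing volumes, we see that Lemma~\ref{lemma-geom} applies with $p=d$ and $D=O(q)$. Now use Theorem~\ref{thm-main}.
\end{proof}

A coloring has \emph{clustering} at most $c$ if every monochromatic component has at most $c$ vertices. Alon, Ding, Oporowski and Vertigan~\cite{adov} proved that graphs of bounded degree and tree-width have $2$-colorings with bounded clustering.
The proof of the next lemma adapts an idea from~\cite{demww}. By $G^3$ we denote the graph obtained from $G$ by joining all pairs of vertices at distance at most $3$.

\begin{lemma}\label{lemma-cluster}
If $G$ has maximum degree at most $q$ and $V(G)$ has a partition into sets $A_1,A_2$ that induce subgraphs of $G^3$ of tree-width at most $w$, then $G$ has a $3$-coloring with clustering bounded in terms of $q$ and $w$.
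\end{lemma}
\begin{proof}
Let $X$ be the set of vertices of $A_2$ with a neighbor in $A_1$, and let $L_1=A_1$ and $L_2=A_2\setminus X$. No edge of $G$ joins $L_1$ to $L_2$.
The graph $G[L_2\cup X]$ has tree-width at most $w$. The graph $G[L_1\cup X]$ also has bounded tree-width. Indeed, sending each vertex of $X$ to a neighbor in $A_1$ maps it to $G^3[A_1]$ with fibers of size at most $q+1$, and adjacent vertices go to equal or adjacent ones.

Color $G[X]$ by colors $1$ and $2$ with bounded clustering, and let $X_1$ and $X_2$ be the color classes.
For $j\in\{1,2\}$, let $G_j$ be obtained from $G[L_j]$ by joining any two vertices that have neighbors in the same component of $G[X_j]$.
This graph has bounded degree. It also has bounded tree-width: in a tree decomposition of $G[L_j\cup X_j]$, replace each vertex of $X_j$ by all neighbors in $L_j$ of its component.
Color $G_j$ by colors $j$ and $3$ with bounded clustering.

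A component of color $3$ in $G$ lies in $L_1$ or in $L_2$. A component of color $j\in\{1,2\}$ lies in $L_j\cup X_j$, and its intersection with $L_j$ is empty or connected in $G_j$. All these components thus have bounded size.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-sharp}]
Tile the upper half-space of $\bb{R}^3$ by the closed cubes
$$[a\ell,(a+1)\ell]\times[b\ell,(b+1)\ell]\times[\ell,2\ell],$$
where $a,b\in\bb{Z}$ and $\ell$ is an integer power of $2$. This is the binary tiling of hyperbolic $3$-space. Its intersection graph $W$ has bounded degree. Our class consists of the finite subgraphs of $W^3$.

For a tile $v$ of side $\ell$, let $S_v$ be the union of the tiles at distance at most $2$ from $v$ in $W$. This set has diameter $O(\ell)$ and lies at heights between $\ell/4$ and $8\ell$, and the sets of tiles adjacent in $W^3$ intersect.
A ball of radius $r$ meets $S_v$ for $O(1)$ tiles of side greater than $r$, and for $O(4^j)$ tiles of side between $2^{-j-1}r$ and $2^{-j}r$, for each $j\ge0$.
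Since $\sum_j4^j2^{-jp}$ converges for $p>2$, the class has $\ell_p$-separators by Lemma~\ref{lemma-geom}.
The same count shows that in an $n$-vertex graph of the class, the function $\gamma$ from the proof of that lemma satisfies $\sum_v\gamma(v)=O(\sqrt n)$. Taking $\mu$ uniform and using Menger's theorem, we find $O(\sqrt n)$ vertices whose deletion leaves components of size at most $(1-\alpha)n$. A bounded number of repetitions gives a balanced separator.

Suppose that every graph of the class has a partition into two parts of tree-width at most $w$. For $R>1$, let
$$\Omega=\{(x,y,z):1\le z\le R,\ |x|\le Rz,\ |y|\le Rz\},$$
and let $G$ be the subgraph of $W$ induced by the tiles that meet $\Omega$. Since $G^3$ belongs to the class, Lemma~\ref{lemma-cluster} gives a $3$-coloring of $G$ with clustering at most $c$, where $c$ does not depend on $R$.
The polytope $\Omega$ is combinatorially a cube, and the three colors cover it by three closed sets. By the $3$-dimensional HEX theorem~\cite{gale}, a connected component of one of these sets meets two opposite faces of $\Omega$.

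Thus a connected union of at most $c$ tiles meets two opposite faces. Let $z_0$ be its lowest height. Its heights are at most $2^cz_0$, and its width in each horizontal direction is at most $c2^cz_0$.
If it meets the top and the bottom face, then $R\le2^c$. Otherwise $2Rz_0\le c2^cz_0$. Both are false for large $R$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{adov} N.~Alon, G.~Ding, B.~Oporowski, and D.~Vertigan, \emph{Partitioning into graphs with only small components}, J. Combin. Theory Ser. B, 87 (2003), pp.~231--243.

\bibitem{baker} B.~S. Baker, \emph{Approximation algorithms for NP-complete problems on planar graphs}, J. ACM, 41 (1994), pp.~153--180.

\bibitem{bdn} E.~Berger, Z.~Dvo\v{r}\'ak, and S.~Norin, \emph{Treewidth of grid subsets}, arXiv:1512.06441.

\bibitem{blr} P.~Biswal, J.~R. Lee, and S.~Rao, \emph{Eigenvalue bounds, spectral partitioning, and metrical deformations via flows}, J. ACM, 57 (2010), Art.~13.

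\bibitem{bkllm} \'E.~Bonnet, T.~Korhonen, H.~Le, J.~Li, and T.~Masa\v{r}\'{\i}k, \emph{Separator theorem for minor-free graphs in linear time}, preprint, 2025.

\bibitem{cf} J.~Conroy and A.~Filtser, \emph{How to protect yourself from threatening skeletons: Optimal padded decompositions for minor-free graphs}, arXiv:2504.00278.

\bibitem{cls} J.~Conroy, H.~Le, and J.~Spalding-Jamieson, \emph{$K_h$-minor-free graphs have balanced separators of size $O(h\sqrt n)$}, arXiv:2611.00663.

\bibitem{dhk} E.~D. Demaine, M.~Hajiaghayi, and K.~Kawarabayashi, \emph{Algorithmic graph minor theory: Decomposition, approximation, and coloring}, in Proc. FOCS 2005, pp.~637--646.

\bibitem{devos} M.~DeVos, G.~Ding, B.~Oporowski, D.~P. Sanders, B.~Reed, P.~Seymour, and D.~Vertigan, \emph{Excluding any graph as a minor allows a low tree-width 2-coloring}, J. Combin. Theory Ser. B, 91 (2004), pp.~25--41.

\bibitem{demww} V.~Dujmovi\'c, L.~Esperet, P.~Morin, B.~Walczak, and D.~R. Wood, \emph{Clustered 3-colouring graphs of bounded degree}, Combin. Probab. Comput., 31 (2022), pp.~123--135.

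\bibitem{dmw} V.~Dujmovi\'c, P.~Morin, and D.~R. Wood, \emph{Layered separators in minor-closed graph classes with applications}, J. Combin. Theory Ser. B, 127 (2017), pp.~111--147.

\bibitem{dvorak} Z.~Dvo\v{r}\'ak, \emph{Sublinear separators, fragility and subexponential expansion}, European J. Combin., 52 (2016), pp.~103--119.

\bibitem{box} Z.~Dvo\v{r}\'ak, D.~Gon\c{c}alves, A.~Lahiri, J.~Tan, and T.~Ueckerdt, \emph{On comparable box dimension}, arXiv:2203.07686.

\bibitem{eppstein} D.~Eppstein, \emph{Diameter and treewidth in minor-closed graph families}, Algorithmica, 27 (2000), pp.~275--291.

\bibitem{ff} H.~Federer and W.~H. Fleming, \emph{Normal and integral currents}, Ann. of Math., 72 (1960), pp.~458--520.

\bibitem{gale} D.~Gale, \emph{The game of Hex and the Brouwer fixed-point theorem}, Amer. Math. Monthly, 86 (1979), pp.~818--827.

\bibitem{ght} J.~R. Gilbert, J.~P. Hutchinson, and R.~E. Tarjan, \emph{A separator theorem for graphs of bounded genus}, J. Algorithms, 5 (1984), pp.~391--407.

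\bibitem{gsw} M.~Gorsky, M.~T. Seweryn, and S.~Wiederrecht, \emph{Polynomial bounds for the Graph Minor Structure Theorem}, arXiv:2504.02532.

\bibitem{ks} B.~Kolbe and J.~Spalding-Jamieson, \emph{On eigenvalue bounds for bounded genus graphs and minor-free graphs}, arXiv:2608.27179.

\bibitem{kl} T.~Korhonen and D.~Lokshtanov, \emph{Induced-minor-free graphs: Separator theorem, subexponential algorithms, and improved hardness of recognition}, in Proc. SODA 2024.

\bibitem{mttv} G.~L. Miller, S.-H. Teng, W.~Thurston, and S.~A. Vavasis, \emph{Separators for sphere-packings and nearest neighbor graphs}, J. ACM, 44 (1997), pp.~1--29.

\bibitem{st} P.~D. Seymour and R.~Thomas, \emph{Graph searching and a min-max theorem for tree-width}, J. Combin. Theory Ser. B, 58 (1993), pp.~22--33.

\end{thebibliography}

\end{document}
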